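# Distance in the pants graph is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lackenby and Yazdi asked whether the distance between two pants decompositions of a surface can be computed in polynomial time. We show that it can if and only if $\mathsf P=\mathsf{NP}$. The decision problem is NP-complete, already for closed surfaces and for spheres with holes. It is also NP-hard to approximate the distance within a factor $1.17$. Membership in NP rests on the method of Aramayona, Parlier and Shackleton, which projects paths in the pants graph to Farey subgraphs.

## 1. Introduction

Let $S$ be a compact connected orientable surface with $\chi(S)<0$, other than a pair of pants. A *curve* is an isotopy class of non-contractible, non-peripheral simple loops. A *pants decomposition* is a maximal set of disjoint curves. An *elementary move* replaces one curve by another that meets it once in a one-holed torus, or twice in a four-holed sphere. Pants decompositions and elementary moves form the *pants graph* [HT]. We write $d$ for its metric and $i$ for geometric intersection number.

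**Question** ([LY, Question 10.1]). Is there an algorithm that, given $S$ and pants decompositions $P,Q$, computes $d(P,Q)$ in time polynomial in $|\chi(S)|$ and $\log(1+i(P,Q))$?

### Previous results

The pants graph is locally infinite, so even computability is not obvious. As noted in [LY], it follows from work of Irmer [Ir]. Lackenby and Yazdi construct in polynomial time a path of length $O(\chi(S)^2\log i(P,Q))$, which need not be a geodesic. Exact distances are understood within Farey subgraphs [APS] and their products [TZ], because these are totally geodesic. To our knowledge, neither membership in NP nor any hardness result was known.

For comparison, Bell and Webb compute distance in the curve graph of a fixed surface in polynomial time [BW]. Distance is NP-complete in two related families of finite graphs: the nearest-neighbour-interchange graphs of trees [DH+], and, by a recent theorem of Dorfer, the flip graphs of convex polygons [Do]. These are respectively quotients and subgraphs of pants graphs. Each relation gives only a one-sided comparison of distances.

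### New results

The problem **Pants Distance** takes as input a triangulated surface $S$, the normal coordinates of $P$ and $Q$ in binary, and an integer $k$. It asks whether $d(P,Q)\le k$.

**Theorem 1.** *Pants Distance is NP-complete. It is NP-hard for closed surfaces, and for spheres with holes, even if the coordinates are written in unary. The question of Lackenby and Yazdi has a positive answer if and only if $\mathsf P=\mathsf{NP}$.*

**Theorem 2.** *For closed surfaces, it is NP-hard to approximate $d(P,Q)$ within any constant factor less than $4-2\sqrt2=1.171\ldots$. Assuming the Unique Games Conjecture, the same holds for every constant factor less than $2$.*

A proof of the Unique Games Conjecture has recently been announced [UG]. We do not rely on it.

Membership in NP comes from the next theorem, whose constants do not depend on the surface. Suppose the triangulation has $\tau$ triangles. The *weight* $w(C)$ of a 1-manifold $C$ in general position is its number of intersections with the edges. For a curve $\gamma$, let $\ell(\gamma)$ be the least weight of a representative. Extend $\ell$ additively to sets of curves.

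**Theorem 3.** *If $d(P,Q)=L\ge1$, there is a geodesic $P=P_0,\dots,P_L=Q$ with*
$$\ell(P_t)\le(20L)^t\,\bigl(\ell(P)+\ell(Q)+\tau\bigr)\qquad(0\le t\le L).$$

As in the question, the surface is part of the input. We do not decide whether the problem is solvable in polynomial time on each fixed surface.

### Methods and credit

The key idea of [APS] is to follow an arbitrary path through its footprints on a one-holed torus or four-holed sphere. The footprints determine vertices of a Farey graph, and these move slowly. We apply this to the subsurface supporting each move of a geodesic. If the removed curve never returns, the projection nearly determines its replacement. If it does return, we twist the intervening part of the geodesic. Our slope coordinate plays the role of the annular projection of [MM], and control of twisting along geodesics also appears in [Ir].

For hardness we adapt the blow-ups and conflict graphs of [BKUV] and [Do]. We realise an arbitrary directed graph as a conflict graph on a surface, and prove a lower bound that holds for all paths in the pants graph.

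## 2. Tools

We use standard facts on minimal position [FM] and three cited results.

* **(A)** [LY, Theorem 1.2] We have $d(P,Q)=O\bigl(\chi(S)^2\log(2+i(P,Q))\bigr)$, with a universal constant.
* **(B)** [La, Theorem 1.1] The geometric intersection number of two normal 1-manifolds in a compact orientable surface is computable in time polynomial in $\tau$ and the logarithms of their weights.
* **(C)** [AHT] Within the same time bound, one can count the components of a normal 1-manifold and find their normal coordinates, with multiplicities.

**Lemma 4.** *Two closed embedded 1-manifolds without contractible components can be isotoped into minimal position without increasing the weight of any component.*

*Proof.* If they are not in minimal position, they bound an innermost bigon. Replace its heavier side by a parallel copy of its lighter side, choosing either in case of a tie. This removes two crossings and increases no weight. Repeat. ∎

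A least-weight representative of a curve is normal. By Lemma 4 and induction, every pants decomposition $R$ therefore has an embedded normal representative of weight $\ell(R)$.

## 3. Projecting a path to a Farey graph

Fix a pants decomposition $R$, represented with weight $\ell(R)$, and a curve $\alpha\in R$. Remove thin neighbourhoods of $\partial S$ and of the curves of $R\setminus\{\alpha\}$. Let $X$ be the component containing $\alpha$. The loops parallel to $\partial S$ have total weight at most $3\tau$, so
$$w(\partial X)\le2\ell(R)+3\tau.\tag{1}$$

Put $\kappa=1$ if $X$ is a one-holed torus, and $\kappa=2$ if it is a four-holed sphere. Curves in $X$ correspond to primitive vectors $\pm(p,q)\in\mathbb Z^2$, with
$$i\bigl((p,q),(p',q')\bigr)=\kappa\,|pq'-qp'|.$$
Choose coordinates with $\alpha=(1,0)$. Every other curve $\delta=(p,q)$ has a finite *slope* $\sigma(\delta)=p/q$. The curves that can replace $\alpha$ in an elementary move are those of integer slope. The Dehn twist $T_\alpha$ translates slopes by $\pm\kappa$. Since denominators are non-zero integers,
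$$|\sigma(\delta)-\sigma(\delta')|\le i(\delta,\delta')\qquad(\delta,\delta'\ne\alpha).\tag{2}$$

Put a pants decomposition $R'$ in minimal position with $\partial X$. Following [APS], its *footprints* are the arcs and non-peripheral loops of $R'\cap X$. Their isotopy classes in $X$ are well defined. Each footprint $a$ is disjoint from exactly one curve $\delta(a)$ of $X$. If $a$ is a loop, then $\delta(a)=a$. If $a$ is an arc, then $\delta(a)$ is a boundary component of a regular neighbourhood of $a\cup\partial X$. In both cases
$$\ell(\delta(a))\le2w(a)+w(\partial X).\tag{3}$$
Define
$$\Sigma(R')=\{\sigma(\delta(a)) : a\text{ is a footprint of }R',\ \delta(a)\neq\alpha\}\subset\mathbb Q.$$

**Lemma 5.** *Let $R=R_0,R_1,\dots,R_n$ be a path whose first move replaces $\alpha$ by $\alpha'$. Suppose $\alpha\notin R_j$ for all $j\ge1$. Then $\Sigma(R_n)$ is non-empty, and $|\sigma(\alpha')-s|\le12n$ for every $s\in\Sigma(R_n)$.*

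*Proof.* Let $j\ge1$, and put $R_j$ in minimal position with $\alpha\cup\partial X$. Since $R_j$ is maximal and does not contain $\alpha$, some footprint $a$ crosses $\alpha$. It forms no bigon with $\alpha$, so $\delta(a)\ne\alpha$. Thus $\Sigma(R_j)\neq\emptyset$.

Let $a$ and $b$ be footprints of $R_j$ and $R_{j+1}$. Using geodesics in a hyperbolic metric, we may assume that they coincide or cross at most twice. If they coincide, then $\delta(a)=\delta(b)$. Otherwise, the representative of $\delta(a)$ described above meets $b$ at most six times: twice for each crossing, and once near each endpoint of $b$. Constructing $\delta(b)$ from a much thinner neighbourhood gives $i(\delta(a),\delta(b))\le12$.

By (2), every element of $\Sigma(R_j)$ is within $12$ of every element of $\Sigma(R_{j+1})$. Since $\Sigma(R_1)=\{\sigma(\alpha')\}$, the lemma follows. ∎

The next lemma converts slopes into weights. It is the usual smoothing argument for convexity of length; compare [MR].

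**Lemma 6.** *Let $\delta\neq\alpha$ be a curve in $X$, and let $\gamma$ have integer slope $n$. Then*
$$\ell(\gamma)\le\ell(\delta)+|n-\sigma(\delta)|\,\ell(\alpha).$$

*Proof.* Write $\delta=(p,q)$ with $q\geq1$, and put $r=|qn-p|$. By Lemma 4, $\alpha$ and $\delta$ have least-weight representatives in minimal position. Minimal position is unique up to ambient isotopy [FM, Lemma 2.9]. So this pair is isotopic to the linear pair in the flat model of $X$, which is a torus or its quotient by $-1$, with holes removed.

Take $\delta$ and $r$ parallel copies of $\alpha$, and smooth all crossings with the same handedness. On the torus this is an oriented smoothing, and it gives the linear multicurve $(p\pm r,q)$. No contractible loop arises, because all oriented segments are increasing for a suitable linear functional. For the four-holed sphere the same formula follows by lifting to the torus, where each curve has two preimages.

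One choice of handedness gives $(qn,q)$, that is, $q$ copies of $\gamma$. Smoothing preserves weight, so $q\,\ell(\gamma)\le\ell(\delta)+r\,\ell(\alpha)$. Divide by $q$. ∎

**Lemma 7.** *There is a curve $\delta\ne\alpha$ in $X$ with $\ell(\delta)\le4\ell(R)+5\tau$.*

*Proof.* Cut $S$ along any subset of $R$. The edges of the triangulation divide the result into at most $\tau+\ell(R)$ discs. Any two boundary circles of the same component are joined by an embedded arc visiting each disc at most once. Such an arc has weight at most $\tau+\ell(R)$.

If $\kappa=1$, cut along $R$, join the two sides of $\alpha$ by such an arc, and close it up along $\alpha$. The resulting curve crosses $\alpha$ once and has weight at most $\tau+2\ell(R)$.

If $\kappa=2$, cut along $R\setminus\{\alpha\}$. Take such an arc $a$ between two components of $\partial X$ on opposite sides of $\alpha$. Then $\delta(a)\ne\alpha$, and (1) and (3) give the bound. ∎

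## 4. Geodesics of small weight

### Proof of Theorem 3

Put $M_t=(20L)^t(\ell(P)+\ell(Q)+\tau)$. Suppose that a geodesic from $P$ to $Q$ satisfies $\ell(P_j)\le M_j$ for all $j\le t$, where $t<L$. Every geodesic does so for $t=0$. We arrange the bound for $t+1$ without changing $P_0,\dots,P_t$ or $P_L$.

Let the next move replace $\alpha$ by $\alpha'$. Use the notation of Section 3 with $R=P_t$.

*Case 1: $\alpha\in P_s$ for some $s>t$.* The twist $T_\alpha$ is an automorphism of the pants graph fixing $P_t$ and $P_s$. So, for any integer $r$, replacing $P_j$ by $T_\alpha^r(P_j)$ for $t\le j\le s$ gives another geodesic from $P$ to $Q$.

Take $\delta$ from Lemma 7. Since $\kappa\le2$, we can choose $r$ so that the new $\alpha'$ satisfies $|\sigma(\alpha')-\sigma(\delta)|\le1$. Lemma 6 gives
$$\ell(\alpha')\le5\ell(P_t)+5\tau\le10M_t.$$

*Case 2: $\alpha\notin P_s$ for all $s>t$.* Leave the geodesic unchanged. By Lemma 4, we may put $Q$ and $\partial X$ in minimal position while keeping (1) and $w(Q)=\ell(Q)$. By Lemma 5, some footprint $a$ of $Q$ has $\delta(a)\ne\alpha$ and $|\sigma(\alpha')-\sigma(\delta(a))|\le12L$. By (1) and (3),
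$$\ell(\delta(a))\le2\ell(Q)+2\ell(P_t)+3\tau\le7M_t.$$
Lemma 6 gives $\ell(\alpha')\le(12L+7)M_t$.

In both cases $\ell(P_{t+1})\le\ell(P_t)+\ell(\alpha')\le20L\,M_t=M_{t+1}$. ∎

**Corollary 8.** *Pants Distance is in NP.*

*Proof.* A certificate lists at most $k$ moves. For each move it names the curve removed and gives the normal coordinates of its replacement.

Since $i(P,Q)\le w(P)w(Q)$, result (A) bounds $L=d(P,Q)$ by a polynomial in the input size. By Theorem 3, some geodesic has coordinates with
$$O\bigl(L\log(L+1)+\log(\ell(P)+\ell(Q)+\tau)\bigr)$$
bits each. So every yes-instance has a certificate of polynomial size.

The verifier splits $P$ into components using (C). Suppose it has reached a pants decomposition $R$, and the next move is to replace $\alpha$ by $\alpha'$.

It first finds $\kappa$. We have $\kappa=2$ exactly when $[\alpha]$ lies in the span of the other curves of $R$ in $H_1(S,\partial S;\mathbb Z/2)$. Indeed, in a four-holed sphere $\alpha$ is homologous to the sum of two boundary circles. In a one-holed torus, some loop crosses $\alpha$ once and misses the other curves. The test is linear algebra, since the edge weights modulo 2 are cocycles representing the dual classes.

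Using (B) and (C), the verifier then checks that:

* $\alpha'$ is a connected closed normal 1-manifold;
* $i(\alpha',\gamma)=0$ for all $\gamma\in R\setminus\{\alpha\}$;
* $i(\alpha',\alpha)=\kappa$.

These conditions say exactly that the replacement is an elementary move. At the end it checks that $i(R,Q)=0$, which for pants decompositions means $R=Q$. ∎

## 5. Encoding a directed graph

Let $D$ be a directed graph without loops, with vertex set $V$ and $m=|V|$. Call $U\subset V$ *acyclic* if it spans no directed cycle. Let $f(D)$ be the least size of a *feedback vertex set*, that is, of the complement of an acyclic set.

A *diagram* for $D$ is a connected ribbon graph $\Gamma$, with all valences at most four, of the following kind.

* For each $v\in V$, it contains a *barbell*: two disjoint cycles $a_v,b_v$ and an edge $e_v$ joining them.
* Distinct barbells are disjoint, except that $a_u$ and $b_v$ may cross transversally at four-valent vertices.
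* The cycles $a_u$ and $b_v$ cross if and only if $u\to v$ is an arc of $D$.

Edges outside the barbells are allowed. The diagram is *planar* if its oriented thickening has genus zero.

Every $D$ has a diagram of linear size. Start with disjoint barbells, create one crossing for each arc, and join the components by extra edges.

**Proposition 9.** *From a diagram for $D$, one can construct in polynomial time a surface $S$, pants decompositions $P,Q$ of polynomial weight, and a positive integer $N$ divisible by $4$, such that*
$$\left|\frac{d(P,Q)}N-\bigl(m+f(D)\bigr)\right|\le\frac14 .$$
*The surface can be taken closed. If the diagram is planar, it can instead be taken to be a sphere with holes.*

The proof occupies this section. Let $n$ be the number of edges of $\Gamma$, and write $f=f(D)$. We choose $N$ at the end.

### 5.1. The surface and its curves

Let $F_0$ be the thickening of $\Gamma$. Along each edge $e_v$ make $N+1$ holes $h_0,\dots,h_N$, in order from $a_v$ to $b_v$. Call the result $F_N$.

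For a sphere with holes, take $S=F_N$. For a closed surface, glue a one-holed torus to every boundary circle of $F_N$. In that case we extend each pants decomposition of $F_N$ by the gluing circles and one fixed curve in each torus. Elementary moves and intersection numbers in $F_N$ are unchanged in $S$.

A neighbourhood of the barbell of $v$, minus its holes, is a sphere $Y_v$ with $N+4$ boundary circles. One is parallel to $a_v$ and one to $b_v$; call them $a$ and $b$. The circles
$$a,\ h_0,\ \dots,\ h_N,\ b$$
are joined in a chain by arcs along $e_v$. An interval $J$ of this list determines a loop $[J]$ surrounding that part of the chain. Disjoint or nested intervals give disjoint loops. Any other two intervals give curves with intersection number two. Define
$$\alpha_{v,j}=[a,h_0,\dots,h_{j-1}],\qquad\beta_{v,j}=[h_j,\dots,h_N,b]\qquad(0\le j\le N+1),$$
$$\zeta_{v,j}=[h_0,\dots,h_j]\qquad(1\le j\le N).$$
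In particular $\alpha_{v,0}=a_v$ and $\beta_{v,N+1}=b_v$. Let $\mathcal A_v,\mathcal B_v,\mathcal Z_v$ consist of the curves $\alpha_{v,j},\beta_{v,j},\zeta_{v,j}$, respectively, with $1\le j\le N$.

Each $\alpha_{v,j}$ is obtained from $a_v$ by pushing a finger along $e_v$, and similarly for $\beta_{v,j}$. Hence all the $\alpha$'s are disjoint, and so are all the $\beta$'s. For $u\ne v$,
$$i(\alpha_{u,j},\beta_{v,l})>0\iff u\to v.\tag{4}$$
Indeed, without the arc $u\to v$ the loops are disjoint. If the arc is present, fill the holes back in, so that the loops become isotopic to $a_u$ and $b_v$ in $F_0$. These cycles cross. They bound no bigon, because every component of $F_0\setminus\Gamma$ contains a boundary circle. This proves (4).

A complete bracketing of the list $a,h_0,\dots,h_N,b$ gives a pants decomposition of $Y_v$. A reassociation $(xy)z\leftrightarrow x(yz)$ is an elementary move. Dropping the index $v$, we obtain three sequences of moves.

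* **Transfer** ($N+1$ moves). Replace $\alpha_j$ by $\beta_{j-1}$ for $j=N+1,\dots,1$. This takes $\mathcal A\cup\{\alpha_{N+1}\}$ to $\mathcal B\cup\{\beta_0\}$, and is supported in $Y_v$.
* **Collapse** ($N$ moves). Replace $\alpha_j$ by $\zeta_j$ for $j=1,\dots,N$. This takes $\mathcal A$ to $\mathcal Z$, and is supported between $\alpha_0$ and $\alpha_{N+1}$.
* **Expansion** ($N$ moves). Replace $\zeta_j$ by $\beta_j$ for $j=N,\dots,1$. This takes $\mathcal Z$ to $\mathcal B$, and is supported between $\beta_0$ and $\beta_{N+1}$.

### 5.2. Completing to pants decompositions

Remove from $F_N$ the holed discs bounded by the curves $\zeta_{v,N}$. The remaining surface $F$ does not depend on $N$. It is the thickening of the graph $\Gamma'$ obtained from $\Gamma$ by inserting a small circle $x_v$ in the middle of each $e_v$.

In $\Gamma'$, the *$a$-half* of a barbell consists of $a_v$, $x_v$ and the edge between them. Its thickening is a pair of pants $A_v$, bounded by $\alpha_{v,0}$, $\alpha_{v,N+1}$ and $\zeta_{v,N}$. Define the *$b$-half* and its thickening $B_v$ similarly.

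Call a curve of $F$ *short* if it is a boundary component of the thickening of a subgraph of $\Gamma'$. Call a pants decomposition short if all its curves are short.

**Lemma 10.**

1. *Given subgraphs $H_1\subset H_2\subset\Gamma'$, one can construct in polynomial time a short pants decomposition of $F$ containing every non-contractible, non-peripheral boundary component of their thickenings.*
2. *Two short pants decompositions are joined by a path of length $O(n^2\log n)$ that keeps their common curves fixed.*

*Proof.* (1) Start with the vertices of $\Gamma'$. Add the edges one at a time, taking those of $H_1$ first and the remaining edges of $H_2$ next. Choose strictly nested neighbourhoods of these subgraphs. Consecutive neighbourhoods differ by annuli and one pair of pants. So their boundaries cut $F$ into discs, annuli and pairs of pants. Discarding contractible loops, peripheral loops and duplicates leaves a pants decomposition, as in [HT, LY]. The drawing has polynomial size, and the loops to discard are found by cutting and computing Euler characteristics.

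(2) A short curve passes through each vertex disc at most four times. Two short curves can be drawn parallel in the bands, so they cross $O(n)$ times. Two short pants decompositions therefore cross $O(n^3)$ times. Cut along their common curves and apply (A) to each component that is not a pair of pants. ∎

A *state* is a map $s:V\to\{\mathrm A,\mathrm B,\mathrm Z\}$. Its *active pants* are the $A_v$ with $s(v)=\mathrm A$ and the $B_v$ with $s(v)=\mathrm B$. We use only states whose active pants are pairwise disjoint.

A pants decomposition $R$ of $F$ is *adapted* to $s$ if every boundary circle of an active pair of pants is in $R$ or peripheral in $F$. In that case, let $R^s$ be obtained by adding $\mathcal A_v$, $\mathcal B_v$ or $\mathcal Z_v$ for each $v$, according to $s(v)$.

This is a pants decomposition of $F_N$. Each active pair of pants has become an annulus with $N+1$ holes, which $\mathcal A_v$ or $\mathcal B_v$ cuts into pairs of pants. If $s(v)=\mathrm Z$, then $\mathcal Z_v$ cuts off the holed disc and decomposes it.

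If $R$ and $R'$ are short and both adapted to $s$, then
$$d\bigl(R^s,(R')^s\bigr)=O(n^2\log n),\quad\text{independently of }N.\tag{5}$$
Indeed, the moves given by Lemma 10(2) are supported in $F$ outside the active pants. They remain elementary moves after the curves are added.

Apply Lemma 10(1) to the union of all the $a$-halves to obtain $R_{\mathrm A}$, and to the union of all the $b$-halves to obtain $R_{\mathrm B}$. Define
$$P=R_{\mathrm A}\cup\bigcup_v\mathcal A_v,\qquad Q=R_{\mathrm B}\cup\bigcup_v\mathcal B_v.$$

### 5.3. The upper bound

**Lemma 11.** $d(P,Q)\le N(m+f)+O(n^3\log n)$.

*Proof.* Let $W$ be a feedback vertex set of size $f$. Order the other vertices as $v_1,\dots,v_{m-f}$, so that all arcs between them go forward.

Starting from $P$, collapse at every vertex of $W$. This takes $Nf$ moves and gives these vertices the state $\mathrm Z$.

Next process $v_1,\dots,v_{m-f}$ in order. When we reach $v_j$, the earlier vertices have state $\mathrm B$, while $v_j$ and the later ones have state $\mathrm A$. Call this state $s$. Inductively, the current decomposition is $R^s$ with $R$ short.

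No arc goes backward, so the following subgraphs of $\Gamma'$ are pairwise disjoint: the $b$-halves of the earlier vertices, the whole barbell of $v_j$, and the $a$-halves of the later vertices. Let $H_2$ be their union. Let $H_1$ be the same union with only the $a$-half at $v_j$. Lemma 10(1) gives a short $R'$ adapted to $s$. Move from $R^s$ to $(R')^s$ using (5).

Now every boundary circle of $Y_{v_j}$ is in the decomposition or peripheral, so we can transfer at $v_j$. This takes $N+1$ moves and gives $v_j$ the state $\mathrm B$. In $R'$ it replaces $\alpha_{v_j,N+1}$ by $\beta_{v_j,0}$. The resulting decomposition of $F$ is short and adapted to the new state.

Finally, use (5) to change the decomposition of $F$ to $R_{\mathrm B}$, and expand at every vertex of $W$. We arrive at $Q$ after at most
$$2Nf+(N+1)(m-f)+(m+1)\,O(n^2\log n)$$
moves. Since $m\le n$, the bound follows. ∎

### 5.4. The lower bound

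**Lemma 12.** $d(P,Q)\ge N(m+f)-m$.

*Proof.* Consider any path of length $L$ from $P$ to $Q$ in the pants graph of $S$, and number its moves in order.

Each curve of $\mathcal A_v$ crosses $\beta_{v,0}\in Q$, so it must be removed at some time. Each curve of $\mathcal B_v$ crosses $\alpha_{v,N+1}\in P$, so it must be introduced. Call a move an *exit* if it removes a curve of $\bigcup\mathcal A_v$ for the first time. Call it an *entry* if it introduces a curve of $\bigcup\mathcal B_v$ for the first time. There are $mN$ exits and $mN$ entries. If $\Delta$ moves are both, then
$$L\ge2mN-\Delta.$$

Let $\lambda(u)$ be the time of the last exit of a curve of $\mathcal A_u$. Until that move, some curve of $\mathcal A_u$ is always present. So (4) gives:

$(*)$ If $u\to v$ and move $t$ introduces a curve of $\mathcal B_v$, then $\lambda(u)\le t$.

Suppose move $t$ is both an exit from $\mathcal A_u$ and an entry into $\mathcal B_v$. Say that it has *type* $(u,v)$.

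If $u\ne v$, the two exchanged curves cross, so $u\to v$ by (4). Then $(*)$ forces $t=\lambda(u)$. There are at most $m$ such moves in total.

Let $U$ be the set of vertices $v$ for which a move of type $(v,v)$ occurs. For each $v\in U$ choose one, at time $t_v$. These times are distinct. If $u,v\in U$ and $u\to v$, then $t_u\le\lambda(u)\le t_v$, so $t_u<t_v$. Hence $U$ is acyclic, and $|U|\le m-f$.

There are at most $N$ moves of each type $(v,v)$. Therefore $\Delta\le N(m-f)+m$, which proves the lemma. ∎

By Lemmas 11 and 12, there is a universal integer $C\ge1$ with
$$|d(P,Q)-N(m+f)|\le Cn^4.$$
Take $N=4Cn^4$. The surface and curves are drawn explicitly with polynomially many discs, bands and arcs. Subdividing and normalising gives, in polynomial time, a triangulation and normal representatives of polynomial weight. This proves Proposition 9. ∎

## 6. Proofs of Theorems 1 and 2

In Proposition 9, for every integer $k$,
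$$f(D)\le k\iff d(P,Q)\le N(m+k)+N/4.\tag{6}$$
Write $\operatorname{vc}(G)$ for the least size of a vertex cover of a graph $G$. Deciding whether $\operatorname{vc}(G)\le k$ is NP-complete, even for planar $G$ [GJS].

### Closed surfaces

Replace each edge of $G$ by two opposite arcs. The resulting directed graph $D$ has $f(D)=\operatorname{vc}(G)$. So (6) proves NP-hardness for closed surfaces.

### Spheres with holes

Let $G$ be a plane graph. Subdivide each edge twice to obtain $G''$. Then
$$\operatorname{vc}(G'')=\operatorname{vc}(G)+|E(G)|.$$
To see this, note that a cover of $G''$ contains at least one new vertex from each original edge. If it contains both, one can be exchanged for the adjacent original vertex. A single new vertex suffices exactly when an end of the original edge is in the cover.

We construct a planar diagram whose barbells are indexed by the vertices of $G''$. At first we draw each $a$ and each $b$ as an arc.

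Near an original vertex $v$ of degree $r$, choose oriented coordinates in which all its edges leave upwards. Let $s_1,\dots,s_r$ be its neighbours in $G''$, from left to right. On the line $y=0$ put
$$a_v=[-r-1,-\tfrac12],\qquad e_v=[-\tfrac12,\tfrac12],\qquad b_v=[\tfrac12,r+1].$$
On the line $y=1$ put $e_{s_j}=[j-\tfrac14,j+\tfrac14]$. Draw $a_{s_j}$ straight from $(j+\tfrac14,1)$ to just beyond $(j,0)$. Draw $b_{s_j}$ straight from $(j-\tfrac14,1)$ to just beyond $(j-r-1,0)$.

In this picture $a_{s_j}$ crosses $b_v$, and $a_v$ crosses $b_{s_j}$. Also, $a_{s_j}$ crosses $b_{s_l}$ exactly when $j<l$. There are no other crossings.

Continue $a_{s_j}$ and $b_{s_j}$ upwards along the two sides of a thin strip around the corresponding edge of $G$. Looking away from $v$, the $a$-arc is on the right. The same holds at the other end of the edge. So at the middle of the strip, the $a$-arc from each end meets the $b$-arc from the other end. Let each such pair cross once and stop.

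Finally, replace each $a$-arc and $b$-arc by the boundary of a thin disc around it, and shorten the joining edges accordingly. Connect different components by extra edges in the plane.

This is a planar diagram of polynomial size. Its directed graph $D$ has two opposite arcs for every edge of $G''$, together with the arcs $s_j\to s_l$ for $j<l$ at each original vertex. These additional arcs form no directed cycle by themselves. Hence a set is acyclic in $D$ exactly when it is independent in $G''$, and
$$f(D)=\operatorname{vc}(G)+|E(G)|.$$
Now (6) proves NP-hardness for spheres with holes.

In both reductions the weights are polynomial, so the coordinates can be written in unary. With Corollary 8, this proves the NP-completeness statements.

### The question of Lackenby and Yazdi

In [LY], $P$ is given as a gluing of pairs of pants. The decomposition $Q$ is given by its intersection and twist numbers relative to $P$, with twists reduced modulo intersection numbers. This reduction does not affect $d(P,Q)$, and the data have size polynomial in $|\chi(S)|$ and $\log(1+i(P,Q))$.

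Our hard instances are explicit drawings with polynomially many crossings. Removing bigons and cutting along $P$ converts them to this format in polynomial time. So a positive answer to the question implies $\mathsf P=\mathsf{NP}$. The same conclusion follows even from an algorithm polynomial in $|\chi(S)|$ and $i(P,Q)$.

Conversely, in this format $Q$ consists of boundedly many parallel families in each pair of pants of $P$ and in each connecting annulus. Triangulate each piece with boundedly many triangles, so that these families are normal. Adding their multiplicities gives normal coordinates in polynomial time. If $\mathsf P=\mathsf{NP}$, Corollary 8 lets us test $d(P,Q)\le k$ in polynomial time. By (A), only polynomially many values of $k$ need testing. This completes the proof of Theorem 1. ∎

### Approximation

We use two known gap theorems. Each holds for every sufficiently small fixed $\varepsilon>0$.

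* For a graph $G$ on $m$ vertices, it is NP-hard to distinguish $\operatorname{vc}(G)\le(1/\sqrt2+\varepsilon)m$ from $\operatorname{vc}(G)\ge(1-\varepsilon)m$ [KMS1, DK+, KMS2].
* Assuming the Unique Games Conjecture, for a directed graph $D$ on $m$ vertices it is NP-hard to distinguish $f(D)\le\varepsilon m$ from $f(D)\ge(1-\varepsilon)m$ [Sv, Theorem 1.1].

Vertices with loops lie in every feedback vertex set, so they can be deleted beforehand at the cost of adjusting $\varepsilon$. Taking disjoint copies, we may also assume $\varepsilon m\ge1/4$.

Apply Proposition 9. In the first setting it is NP-hard to distinguish
$$d(P,Q)\le\bigl(1+1/\sqrt2+2\varepsilon\bigr)mN\qquad\text{from}\qquad d(P,Q)\ge(2-2\varepsilon)mN.$$
As $\varepsilon\to0$, the ratio tends to $2/(1+1/\sqrt2)=4-2\sqrt2$. In the second setting the thresholds are $(1+2\varepsilon)mN$ and $(2-2\varepsilon)mN$, whose ratio tends to $2$. This proves Theorem 2. ∎

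## References

[AHT] I. Agol, J. Hass, W. Thurston, *The computational complexity of knot genus and spanning area*, Trans. Amer. Math. Soc. 358 (2006), 3821–3850.

[APS] J. Aramayona, H. Parlier, K. J. Shackleton, *Totally geodesic subgraphs of the pants complex*, Math. Res. Lett. 15 (2008); arXiv:math/0608752.

[BKUV] H. B. Bjerkevik, L. Kleist, T. Ueckerdt, B. Vogtenhuber, *Flipping non-crossing spanning trees*, SODA 2025; arXiv:2410.23809.

[BW] M. Bell, R. Webb, *Polynomial-time algorithms for the curve graph*, arXiv:1609.09392.

[DH+] B. DasGupta, X. He, T. Jiang, M. Li, J. Tromp, L. Zhang, *On distances between phylogenetic trees*, SODA 1997.

[DK+] I. Dinur, S. Khot, G. Kindler, D. Minzer, M. Safra, *Towards a proof of the 2-to-1 games conjecture?*, STOC 2018.

[Do] J. Dorfer, *Flip distance between triangulations of convex polygons is NP-complete*, arXiv:2602.22874.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

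[GJS] M. Garey, D. Johnson, L. Stockmeyer, *Some simplified NP-complete graph problems*, Theoret. Comput. Sci. 1 (1976), 237–267.

[HT] A. Hatcher, W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980), 221–237.

[Ir] I. Irmer, *Stable lengths on the pants graph are rational*, arXiv:1310.7660.

[KMS1] S. Khot, D. Minzer, M. Safra, *On independent sets, 2-to-2 games, and Grassmann graphs*, STOC 2017.

[KMS2] S. Khot, D. Minzer, M. Safra, *Pseudorandom sets in Grassmann graph have near-perfect expansion*, Ann. of Math. 198 (2023), 1–92.

[La] M. Lackenby, *Some fast algorithms for curves in surfaces*, arXiv:2401.16056.

[LY] M. Lackenby, M. Yazdi, *Bounds for the number of moves between pants decompositions, and between triangulations*, arXiv:2401.14233.

[MM] H. Masur, Y. Minsky, *Geometry of the complex of curves II: Hierarchical structure*, Geom. Funct. Anal. 10 (2000), 902–974.

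[MR] G. McShane, I. Rivin, *A norm on homology of surfaces and counting simple geodesics*, Int. Math. Res. Not. (1995).

[Sv] O. Svensson, *Hardness of vertex deletion and project scheduling*, Theory Comput. 9 (2013); arXiv:1206.3408.

[TZ] S. Taylor, A. Zupan, *Products of Farey graphs are totally geodesic in the pants graph*, J. Topol. Anal. 8 (2016).

[UG] *The Unique Games theorem*, preprint, September 2026, github.com/openai/math.
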